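# Non-round embedded self-shrinking spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** Brendle proved that an embedded self-shrinking 2-sphere in $\mathbb R^3$ is round, and the same has been conjectured in every dimension. We disprove the conjecture by constructing non-round embedded self-shrinking spheres in $\mathbb R^8$ and $\mathbb R^{14}$.

## 1. Introduction

A hypersurface $\Sigma^n\subset\mathbb R^{n+1}$ is a *self-shrinker* if $H=\frac12\langle x,\nu\rangle$. Equivalently, it is a critical point of $\int_\Sigma e^{-|x|^2/4}$. Self-shrinkers model the singularities of mean curvature flow.

Closed embedded examples were constructed by Angenent [2], Møller [16], McGrath [15], Kapouleas–McGrath [13], Riedler [20] and, recently, Palasek [18]. All have nontrivial fundamental group. The basic uniqueness question is whether topology is needed for such examples.

**Conjecture.** *An embedded self-shrinker diffeomorphic to $S^n$ in $\mathbb R^{n+1}$ is the round sphere of radius $\sqrt{2n}$.*

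The question is raised in [6], and for $n=3$ in [7, Open Problem 2]. The 2026 paper [4] records it as a well-known conjecture, open for $n\ge3$. It is known to hold in the following cases:

- $n=1$ (Abresch–Langer [1]);
- $n=2$ (Brendle [3]);
- mean convex shrinkers (Huisken [12]);
- hypersurfaces of revolution (Kleene–Møller [14]).

The classification of closed embedded shrinkers of revolution is completed in the recent preprints [8, 19]. The non-round shrinking spheres known so far have self-intersections [5, 6].

We show that the conjecture is false.

**Theorem 1.** *For $n=7$ and for $n=13$ there is a smooth closed embedded self-shrinker $\Sigma^n\subset\mathbb R^{n+1}$ that is smoothly isotopic to the round sphere but is not round. It is invariant under $SO(4)$ when $n=7$ and under $G_2$ when $n=13$. Its mean curvature changes sign.*

Thus an embedded, unknotted sphere can contract to a point by mean curvature without becoming round. Taking the products $\Sigma^7\times\mathbb R^{n-7}$ gives:

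**Corollary 2.** *For every $n\ge7$ there is a properly embedded self-shrinker in $\mathbb R^{n+1}$ that is isotopic to a standard $S^k\times\mathbb R^{n-k}$ but is not one of the standard ones.*

For $n=2$ there is no such shrinker [3]. We do not settle the conjecture for closed spheres in dimensions other than 7 and 13. In particular, the case $n=3$ remains open.

**Method.** We use the equivariant reduction of Hsiang–Lawson [11], which Riedler [20] applied to shrinkers. Our spheres oscillate about a minimal cone, as do Hsiang's non-equatorial minimal spheres in $S^{n+1}$ [10]. Here there is no symmetry exchanging the two ends of the profile curve, and no small parameter. The construction rests on a quantitative fact, Proposition 6: a profile curve that starts very far from the origin crosses the cone three times and then begins to turn back.

We prove this by comparison with explicit approximate solutions, in the spirit of [16]. The first comparison uses the relative entropy method (see [9]). No numerical integration of a differential equation enters the proof. Every constant comes from evaluating an elementary expression given in the text.

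## 2. The profile equation

Let $m\in\{1,2\}$, $n=6m+1$ and $b=n/6$. For $m=1$, let $SO(4)$ act on $\mathbb R^8$ by the isotropy representation of $G_2/SO(4)$. For $m=2$, let $G_2$ act on $\mathbb R^{14}$ by the adjoint representation.

The orbits in $S^n$ form an isoparametric family with six principal curvatures, each of multiplicity $m$. We use these classical facts ([11, 17]; see also [20, §2.1]).

- There are two singular orbits $M_\pm$. They are smooth, have codimension $m+1$, and lie at distance $\pi/6$ from each other.
- For $0<\theta<\pi$, the points at distance $\theta/6$ from $M_+$ form one orbit, of volume $\mathrm{const}\cdot\sin^m\theta$.
- The function $\cos\theta$ is the restriction to $S^n$ of a polynomial $F$.

On the orbit space of $\mathbb R^{n+1}\setminus\{0\}$ use the coordinates
$$t=3\log\frac{2n}{|x|^2},\qquad \psi=\arcsin F\Big(\frac{x}{|x|}\Big)\in\Big[-\frac\pi2,\frac\pi2\Big].$$
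So $t$ increases towards the origin, $\{t=0\}$ is the round shrinker, and $\{\psi=0\}$ is a minimal cone. Put
$$z=be^{-t/3},\qquad D=b-z,\qquad\text{so that}\qquad \dot D=z/3 .$$
The function $D$ is increasing, has the sign of $t$, and satisfies $D<b<m+1$.

The hypersurface generated by a graph $\psi(t)$ has Gaussian area
$$\mathrm{const}\int e^{V}\cos^m\psi\,\sqrt{1+\dot\psi^2}\,dt,$$
where $V=n\log|x|-|x|^2/4$ and hence $\dot V=-D$. By symmetric criticality [11], it is a self-shrinker exactly when
$$\dot\psi=\tan\alpha,\qquad \dot\alpha=D\tan\alpha-m\tan\psi,\qquad (\psi,\alpha)\in\Big(-\frac\pi2,\frac\pi2\Big)^2. \tag{1}$$
This system is invariant under $(\psi,\alpha)\mapsto(-\psi,-\alpha)$. We consider only nonzero solutions, and write
$$u=\sin\psi,\qquad J=\cos\alpha\cos^m\psi,\qquad (\psi,\alpha)=\rho\,(\sin\varphi,\cos\varphi),$$
with the phase $\varphi$ continuous. Then
$$\dot J=-DJ\tan^2\alpha=-D\cos^m\psi\,\sin\alpha\;\dot\psi, \tag{2}$$
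$$\rho^2\dot\varphi=\alpha\tan\alpha-D\psi\tan\alpha+m\psi\tan\psi. \tag{3}$$

**Lemma 3.**

(a) *$\dot\varphi>0$ whenever $\psi=0$, $\alpha=0$ or $\alpha=\psi$.*

(b) *Let $T$ be the right endpoint of the maximal interval of existence. If $T<\infty$, then $T>0$ and $J\to0$ as $t\uparrow T$. If $T=\infty$, then $\varphi\to\infty$.*

*Proof.* Part (a) follows from (3) and $D<m+1$. By (2), $J$ increases for $t<0$ and decreases for $t>0$. The sets $\{J\ge c\}$, $c>0$, are compact, which gives the first claim in (b).

Suppose $T=\infty$ and $\varphi\not\to\infty$. By (a), $\psi$ and $\alpha$ eventually have fixed signs, say $\psi>0$. If $\alpha<0$, then $\dot\alpha<0$ for large $t$, so $\psi$ reaches $0$. If $\alpha>0$, then $\frac d{dt}(\alpha-b\psi)\le-m\tan\psi\le-c<0$. Both are impossible. ∎

**Lemma 4.**

(a) *For every $\tau<0$ there is a solution $\gamma_\tau$ of (1) with $(\psi,\alpha)\to(\frac\pi2,-\frac\pi2)$ as $t\downarrow\tau$. It depends continuously on $\tau$.*

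(b) *Suppose that a solution has $J\to0$, and $|\psi|\to\frac\pi2$ monotonically, as $t$ tends to a finite endpoint $t_e\neq0$. Then the hypersurface extends smoothly across the singular orbit, $u$ is smooth up to $t_e$, and $\dot u(t_e)\ne0$.*

*Proof.* Put $\theta=\frac\pi2-|\psi|$ and $c=\cos\alpha$. By (2), near such an endpoint the system is equivalent to
$$c(\theta)\sin^m\theta=\int_0^\theta|D(t)|\sqrt{1-c^2}\,\sin^m\vartheta\,d\vartheta,\qquad |t-t_e|=\int_0^\theta\frac{c\,d\vartheta}{\sqrt{1-c^2}}. \tag{4}$$

For (a), set $t=\tau+\int_0^\theta c\,(1-c^2)^{-1/2}$. The first equation is then a fixed point problem for continuous functions $c:[0,\theta_0]\to[0,\frac12]$. For small $\theta_0$ it is a contraction, locally uniformly in $\tau$. Continue its solution by (1).

For (b), equation (4) gives
$$c=\frac{|D(t_e)|}{m+1}\,\theta+o(\theta),\qquad \frac{dc}{d\theta}=O(1). \tag{5}$$
So the hypersurface is a $C^{1,1}$ radial graph over a full neighbourhood of the singular orbit in $S^n$. It solves the shrinker equation almost everywhere, so it is smooth by elliptic regularity. Hence $t$ is a smooth even function of $\theta$, with nonzero second derivative at $0$. It is therefore a smooth function of $|u|=\cos\theta$ with nonzero derivative. ∎

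**Lemma 5.** *Suppose that $\gamma_\tau$ is defined on $(\tau,T)$ with $0<T<\infty$, and that $\psi\downarrow-\frac\pi2$ as $t\uparrow T$. Then*
$$\Sigma=\{x:\ \tau\le t(x)\le T,\ \ F(x/|x|)=u(t(x))\}$$
*is a smooth closed embedded self-shrinker. It is smoothly isotopic to the round sphere, and it is not round.*

*Proof.* By Lemma 4, $u$ is smooth on $[\tau,T]$. It satisfies $u(\tau)=1$, $u(T)=-1$, $|u|<1$ in between, and $\dot u<0$ at both ends.

Let $u_1$ be the affine function with the same end values. Every $u_s=(1-s)u+su_1$, $0\le s\le 1$, has the properties just listed. Since $F|_{S^n}$ is critical only where $F=\pm1$, the sets $\{F(x/|x|)=u_s(t(x))\}$ are compact regular level sets. They form a smooth isotopy from $\Sigma$ to a radial graph over $S^n$.

Finally, a round shrinker is centred at the origin, whereas $|x|$ is not constant on $\Sigma$. ∎

## 3. The shooting argument

Normalize the phase of $\gamma_\tau$ by $\varphi\to3\pi/4$ as $t\downarrow\tau$. The zeros $t_1<t_2<\cdots$ of $\psi$ then occur at $\varphi=\pi,2\pi,\dots$.

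Call $\tau$ *turning* if $\varphi$ attains the value $13\pi/4$, at some time $T_\tau$. This means that $\psi$ has three zeros, after which the solution reaches the diagonal $\alpha=\psi$. By Lemma 3(a), the set of turning $\tau$ is open.

**Proposition 6.** *For $m=1$ and $m=2$, every sufficiently negative $\tau$ is turning.*

We prove this in Sections 4–6. First we deduce Theorem 1.

**Lemma 7.** *For each $\delta\in(0,1]$ there is $c_\delta>0$ with the following property. If $\tau$ is turning, $\tau<t\le T_\tau$ and $\cos\psi(t)\ge\delta$, then $J(t)\ge c_\delta\min(|t|,1)$.*

*Proof.* We may assume that $t\neq0$ and $J(t)\le\frac12(\delta/2)^{m+1}$. Follow the solution from $t$ in the direction of increasing $|t|$. Then $J$ decreases and $|D|$ increases.

The solution reaches $\cos\psi\le\delta/2$. If $t<0$, this is because $\psi\to\pi/2$. If $t>0$, it is because $\cos^{m+1}\psi=J$ at time $T_\tau$. So it crosses a band $\delta/2\le\cos\psi\le\delta$. There (2) gives
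$$|dJ|=|D|\sqrt{\cos^{2m}\psi-J^2}\;|d\psi|\ge\tfrac12(\delta/2)^m\,|D(t)|\,|d\psi| .$$
Since $J$ stays positive and $|D(t)|\ge c\min(|t|,1)$, the claim follows. ∎

**Lemma 8.** *Turning values of $\tau$ do not accumulate at $0$.*

*Proof.* Suppose that $\tau\uparrow0$ through turning values. On $(\tau,T_\tau]$ the total variation of $\psi$ is at most $3\pi$. By (2), $J\le3\pi|D(\tau)|\to0$ uniformly there.

One of the intervals $[t_1,t_2]$ and $[t_2,t_3]$ lies on one side of $0$. Call it $I$, and let $t'$ be its endpoint farther from $0$. On $I$ we have
$$dt=\cot|\alpha|\,|d\psi|\ge J(t')\cos^{-m}\psi\,|d\psi| .$$
Also $\max_I|\psi|\to\pi/2$, because $\cos^m\psi=J$ at the maximum. Since $\int_0^{\pi/2}\cos^{-m}\psi\,d\psi=\infty$, we obtain
$$|t'|/J(t')\ge|I|/J(t')\to\infty .$$
On the other hand, Lemma 7 and $J(t')\to0$ give $J(t')\ge c_1|t'|$. This is a contradiction. ∎

*Proof of Theorem 1.* Let $\tau_*$ be the supremum of the turning values. By Proposition 6 and Lemma 8, $-\infty<\tau_*<0$. By openness, $\tau_*$ is not turning. So $\gamma_{\tau_*}$ has $\varphi<13\pi/4$ on its maximal interval $(\tau_*,T)$. By Lemma 3, $0<T<\infty$ and $J\to0$ at $T$.

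Choose turning values $\tau_k\to\tau_*$. For each $t<T$ we have $T_{\tau_k}>t$ for large $k$. Passing to the limit in Lemma 7, we see that $J\to0$ forces $\cos\psi\to0$ as $t\uparrow T$.

Suppose that $\varphi<3\pi$ on $(\tau_*,T)$, and fix $t\in(0,T)$. For large $k$, the third zero of $\gamma_{\tau_k}$ occurs after $t$. Apply Lemma 7 at that zero and use that $J$ decreases at positive times. In the limit this gives $J(t)\ge c_1\min(t,1)$, which contradicts $J\to0$.

Hence $3\pi<\varphi<13\pi/4$ near $T$, and so $\psi\downarrow-\pi/2$. Lemma 5 gives the shrinker. Its mean curvature $H=\pm\frac12|x|\sin\alpha$ changes sign because $\psi$ has three zeros. ∎

## 4. From infinity to the first zero

**Proposition 9.** *For all sufficiently negative $\tau$, the solution $\gamma_\tau$ has a first zero $t_1>-1$, and*
$$m=1:\quad z(t_1)\ge1.568,\ \ |\alpha(t_1)|\le0.1243;\qquad\quad m=2:\quad z(t_1)\ge2.9,\ \ |\alpha(t_1)|\le0.0943 .$$

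### 4.1 An approximate solution

Put $y=m/z$. Then $\dot y=y/3$, and $|D|=(m-by)/y$ for $t<0$. Primes denote $d/dy$. On $[0,y_*]$ define
$$U(y)=(1-y)^3-\eta\,y^3\Big(1-\frac23y\Big),\qquad (\eta,y_*)=\begin{cases}(1/3,\ 0.63),&m=1,\\ (9/50,\ 0.68),&m=2.\end{cases}$$
With $W=1-\frac23y$ and $w=1-y$, this reads
$$U=\tfrac18(9W^4-1)\quad(m=1),\qquad U=\tfrac1{50}(-3+3w+9w^2+35w^3+6w^4)\quad(m=2).$$
So $U$ is decreasing and convex on $[0,y_*]$, with $0<U\le(1-y)^3$.

Let $\Psi=\arcsin U$ and $A=\arctan\dot\Psi<0$. Differentiating gives the residual
$$r:=\dot A-D\tan A+m\tan\Psi=\frac{y^3E(y)\cos^2A}{9(1-U^2)^{3/2}},$$
where
$$\begin{aligned}y^3E={}&(1-U^2)\big[y^2U''+yU'+3(m-by)U'+9mU\big]\\&+\tfrac19y^2U'^2\big[3(m-by)U'+9(m+1)U\big].\end{aligned}$$
For $m=1$ this expands to
$$\tfrac{64}{3}E=-7-21W+42W^2+28W^3+12W^4-6W^5-34W^6-52W^7-61W^8+35W^9 .$$
For $m=2$ it expands to
$$\begin{aligned}\tfrac{62500}{3}E={}&-15582+37092w+24750w^2-10616w^3-45949w^4\\&-53898w^5-27362w^6-2470w^7+1311w^8+224w^9 .\end{aligned}$$

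Both polynomials are concave on $[0,y_*]$. For $m=1$, the function $W^{-3}E_{WW}$ is decreasing on $(0,1]$ and negative at $W=0.58$. For $m=2$ and $0.32\le w\le1$, the $w^2$ term of $E_{ww}$ outweighs the constant term, and the $w^5$ term outweighs the two terms above it.

To four decimals, the values of $E$ are:

| $y$ | 0 | .1 | .2 | .3 | .4 | .5 | .6 | .63 | .65 | .68 |
|---|---|---|---|---|---|---|---|---|---|---|
| $m=1$ | −3 | −1.5592 | −.6964 | −.2339 | −.0350 | .0021 | −.0496 | −.0744 | | |
| $m=2$ | −4.44 | −2.2529 | −.9325 | −.2189 | .0875 | .1357 | .0332 | | −.0503 | −.1065 |

Moreover $E'(\frac12)=-0.173\ldots$ for $m=1$, and $E'(\frac12)=-0.420\ldots$ for $m=2$. By concavity, $E$ increases on $[0,0.4]$, decreases on $[0.5,y_*]$, and lies below its tangent at $\frac12$. On the successive intervals between the tabulated nodes, $|E|$ is therefore at most
$$\begin{aligned}m=1:&\quad 3,\ 1.56,\ 0.7,\ 0.234,\ 0.036,\ 0.05,\ 0.075;\\ m=2:&\quad 4.44,\ 2.26,\ 0.933,\ 0.219,\ 0.178,\ 0.136,\ 0.051,\ 0.107 .\end{aligned}$$

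Let $t_*$ be the time at which $y=y_*$, and put $g(y)=y/(1-(1-y)^6)$. Since $1-U^2\ge y/g$,
$$\int_{-\infty}^{t_*}\frac{r^2}{|D|}\,dt\le\frac1{27}\int_0^{y_*}\frac{g^3}{m-by}\,E^2\,y^3\,dy .$$
On each interval, bound the increasing factor $g^3/(m-by)$ by its value at the right endpoint, bound $|E|$ as above, and integrate $y^3$ exactly. In units of $10^{-6}$, the contributions to the last integral are at most
$$\begin{aligned}m=1:&\quad 2.5+23.8+48.2+33.2+3.8+30.6+37.4<180,\\ m=2:&\quad 2.7+24.4+41.2+13.7+41.8+97.0+14.9+60.6<297.\end{aligned}$$
Consequently
$$\frac59\int_{-\infty}^{t_*}\frac{r^2}{|D|}\,dt<\varepsilon^2,\qquad \varepsilon=\begin{cases}0.00195,&m=1,\\0.0025,&m=2.\end{cases} \tag{6}$$

### 4.2 Relative entropy

Let
$$B(x,X)=\log\frac{\cos X}{\cos x}-(x-X)\tan X\ \ge\ \tfrac12(x-X)^2,$$
$$\mathcal R(x,X)=\tan x-\tan X-(x-X)\sec^2X .$$
Along $\gamma_\tau$, put $\mathcal H=B(\alpha,A)+mB(\psi,\Psi)$ and $\delta=\tan\alpha-\tan A$. We have
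$$\tfrac d{dt}B(x,X)=(\tan x-\tan X)(\dot x-\dot X)+\dot X\,\mathcal R(x,X).$$
The cross terms in $\dot{\mathcal H}$ cancel, leaving
$$\dot{\mathcal H}=D\delta^2-r\delta+\dot A\,\mathcal R(\alpha,A)+m\dot\Psi\,\mathcal R(\psi,\Psi).$$

Consider times $t\le t_*$ before the first zero of $\psi$. Then $\psi>0$, $\alpha<0$ and $D\le-0.42$. The last term is nonpositive, since $\dot\Psi<0$ and $\tan$ is convex on $[0,\frac\pi2)$.

For the third term, the concavity of $\tan$ on $(-\frac\pi2,0]$ and the bound $|\arctan''|\le\frac23$ give
$$-\tfrac13\delta^2\sec^2A\le\mathcal R(\alpha,A)\le0 .$$
Since $U$ is positive and convex,
$$-\dot A\sec^2A=-\ddot\Psi\le\frac{-\ddot U}{\cos\Psi}\le\frac{y|U'|}{9\cos\Psi}\le\frac{1-U}{9\cos\Psi}\le\frac19 .$$
So the third term is at most $\delta^2/27\le|D|\delta^2/10$. Therefore
$$2\dot{\mathcal H}\le-\frac95|D|\delta^2+2|r\delta|\le\frac59\,\frac{r^2}{|D|}. \tag{7}$$

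### 4.3 The initial layer

We claim that for each small fixed $y$, we have $\mathcal H=O(y)$ at the corresponding time once $\tau$ is sufficiently negative. All constants in this subsection are independent of $\tau$.

Let $k=D\dot u/u=|D|\tan|\alpha|/\tan\psi$. By (5), $k\to m+1$ as $t\downarrow\tau$. By (1),
$$\dot k=|D|\big[m-k+(m+1-k)\tan^2\alpha\big]+\frac{k^2-k\dot D}{|D|}.$$
For bounded $k$, the last term is bounded as $t\to-\infty$. Hence $\frac12\le k\le m+2$ for all $y$ below a fixed small constant. In that range $u>0$ and $-\log u=\int_\tau^tk/|D|$.

For $t\ge\tau+1$ this gives $-\log u\ge cy$. Hence $\tan^2\psi=O(1/y)$ and $\tan^2\alpha=O(y)$. It follows that $\dot k=|D|(m-k)+O(1)$, so $k=m+O(y)$ for $t\ge\tau+2$. Integrating,
$$u=1-3y+O(y^2)+O(e^{\tau/3}).$$

Also $U=1-3y+O(y^2)$ and $A^2=O(y)$. Once $e^{\tau/3}\le y^2$, we thus have
$$\frac{\cos\psi}{\cos\Psi}=1+O(y),\qquad(\psi-\Psi)\tan\Psi=O(y),\qquad B(\alpha,A)=O(y).$$
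This proves the claim.

### 4.4 Proof of Proposition 9

Combine the claim with (6) and (7). For sufficiently negative $\tau$, we obtain
$$(\alpha-A)^2+m(\psi-\Psi)^2\le\varepsilon^2$$
from a small value of $y$ onwards, as long as $\psi>0$ and $t\le t_*$.

We have $\Psi(t_*)=0.00231\ldots$ for $m=1$ and $\Psi(t_*)=0.00182\ldots$ for $m=2$. Both exceed $\varepsilon/\sqrt m$, so $\psi$ stays positive up to $t_*$. The corresponding values of $|A(t_*)|$ are $0.12230\ldots$ and $0.09176\ldots$. Thus at the time $t_*>-1$:
$$\begin{aligned}m=1:&\quad 0<\psi\le0.0043,\quad 0.1203\le|\alpha|\le0.1243,\quad D=-0.4206\ldots;\\ m=2:&\quad 0<\psi\le0.0036,\quad 0.0892\le|\alpha|\le0.0943,\quad D=-0.7745\ldots .\end{aligned}$$

Afterwards,
$$\frac{d|\alpha|}{d(-\psi)}=D+\frac{m\tan\psi}{\tan|\alpha|}.$$
This lies in $[D(t_*),0]$ as long as $\psi\ge0$, $|\alpha|\ge0.08$ and $t\le t_*+0.05$. So $|\alpha|$ decreases, but stays above $0.1184$ for $m=1$ and above $0.0864$ for $m=2$. Hence $\psi$ vanishes within time $0.0364$, respectively $0.0417$. Finally,
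$$\frac{e^{-0.0364/3}}{0.63}>1.568,\qquad \frac{2e^{-0.0417/3}}{0.68}>2.9 .\qquad∎$$

## 5. From the first zero to the third

**Proposition 10.** *For all sufficiently negative $\tau$, the solution $\gamma_\tau$ has a third zero $t_3$, and*
$$m=1:\quad D(t_3)<0.974,\ \ |\alpha(t_3)|\le0.5804;\qquad\quad m=2:\quad D(t_3)<1.496,\ \ |\alpha(t_3)|\le0.36 .$$

We compare (1) with its linearization
$$\dot{\bar\psi}=\bar\alpha,\qquad \dot{\bar\alpha}=D\bar\alpha-m\bar\psi . \tag{8}$$
A *linear arch* is a solution of (8) between consecutive zeros $s_0<s_1$ of $\bar\psi$. We write $\bar\alpha(s_0)=a>0$ and $\bar\alpha(s_1)=-a'$.

### 5.1 Four linear arches

**Lemma 11.** *In each row of the following table, the solution of (8) starting from $(0,a)$ at the time when $z=z_0$ completes an arch, with $a'\le\lambda a$ and $z(s_1)\ge z_1$. The other columns are auxiliary quantities used in the proof.*

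| $m$ | $z_0$ | $\ell_-$ | $\ell_+$ | $\langle Q\rangle_{\ell_+}\ge$ | $\langle-\dot Q\rangle_{\ell_-}\ge$ | $\int_0^{\ell_+}D\le$ | $\lambda$ | $z_1$ |
|---|---|---|---|---|---|---|---|---|
| 1 | 1.568 | 2.84 | 2.94 | 1.146 | .079 | .492 | 1.219 | .588 |
| 1 | .588 | 3.11 | 3.34 | .886 | .067 | 2.713 | 3.680 | .193 |
| 2 | 2.9 | 2.03 | 2.06 | 2.326 | .133 | .142 | 1.043 | 1.459 |
| 2 | 1.459 | 2.15 | 2.33 | 1.820 | .249 | 2.685 | 3.581 | .671 |

*Proof.* Put $s=t-s_0$ and $\bar\psi=a\exp\big(\frac12\int_0^sD\big)\,v$. Then $v(0)=0$, $\dot v(0)=1$ and $\ddot v+Qv=0$, where
$$Q=m-\frac{(b-z)^2}4+\frac z6,\qquad -\dot Q=\frac z6\Big(b+\frac13-z\Big),\qquad z=z_0e^{-s/3}.$$
Write $\langle h\rangle_\ell=\frac2\ell\int_0^\ell h\sin^2(\pi s/\ell)\,ds$. The fifth, sixth and seventh columns follow from the formulas
$$\langle z^j\rangle_\ell=z_0^j\,f\Big(\frac{j\ell}3\Big),\qquad f(x)=\frac{1-e^{-x}}{x\,(1+x^2/4\pi^2)},\qquad \int_0^\ell D=b\ell-3z_0(1-e^{-\ell/3}).$$

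In each row, $\langle Q\rangle_{\ell_+}>\pi^2/\ell_+^2$. By Rayleigh's principle, $v$ has a first positive zero $L\le\ell_+$. Hence $z(s_1)\ge z_0e^{-\ell_+/3}\ge z_1$.

Put $\Omega=\pi/\ell_-$. Then $Q\le\Omega^2$ for $s\ge0$. In rows 1 and 3 this follows from $Q\le m+\frac b6+\frac1{36}$, and in rows 2 and 4 from $Q\le Q|_{s=0}$. By Sturm comparison, $L\ge\ell_-$, and $\Omega v/\sin\Omega s$ is nondecreasing and at least $1$ on $(0,\ell_-)$.

The function $\dot Q$ changes sign at most once, from positive to negative, and $\langle\dot Q\rangle_{\ell_-}<0$. Let $c\ge1$ be the value of $\Omega v/\sin\Omega s$ at the sign change, with $c=1$ if there is none. Then $\dot Qv^2\le c^2\,\dot Q\,\Omega^{-2}\sin^2\Omega s$ on $(0,\ell_-)$. For $s\ge\ell_-$ we have $\dot Q<0$ and $D>0$. Therefore
$$\dot v(L)^2-1=\int_0^L\dot Qv^2\le\frac{\ell_-^3}{2\pi^2}\langle\dot Q\rangle_{\ell_-},$$
and so
$$\frac{a'}a\le\exp\Big(\frac12\int_0^{\ell_+}D\Big)\Big(1-\frac{\ell_-^3}{2\pi^2}\langle-\dot Q\rangle_{\ell_-}\Big)^{1/2}\le\lambda .\qquad∎$$

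We also need bounds on the size of an arch. The quantity $\bar\alpha^2+m\bar\psi^2$ has derivative $2D\bar\alpha^2$, so it is largest at an endpoint:
$$\bar\alpha^2+m\bar\psi^2\le\max(a,a')^2. \tag{9}$$
Suppose that $D(s_0)\ge0$, and let $h=\max\bar\psi$. On the descending part of the arch, $\bar\alpha^2\ge m(h^2-\bar\psi^2)$. Integrating $2D|\bar\alpha|\,|d\bar\psi|$ over that part gives
$$\Big(m+\frac\pi2\sqrt m\,D(s_0)\Big)h^2\le a'^2. \tag{10}$$

### 5.2 Comparison with the nonlinear equation

**Lemma 12.** *Take a linear arch on which $|D|\le\frac{m+1}2$. Let $M\le0.46$ satisfy*
$$e^{mM^2/2}\max\bar\psi<M,\qquad e^{mM^2/2}\max|\bar\alpha|<0.65. \tag{11}$$
*Let a solution of (1) satisfy $\psi(t_0)=0$ and $0<\alpha(t_0)\le a$ at some time $t_0\le s_0$. Then $\psi$ has a next zero $t'\le s_1$. On $[t_0,t']$ we have $\psi<M$ and $|\alpha|<0.65$, and*
$$|\alpha(t')|\le a'e^{mM^2/2}. \tag{12}$$
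*If in addition $t_0\ge0$, then*
$$|\alpha(t')|\le a'(\cos M)^{-m^2/(2m+2)}. \tag{13}$$

*Proof.* Normalize $\varphi(t_0)=0$. Let $[t_0,t')$ be the maximal interval on which $\varphi<\pi$, $\psi<M$ and $|\alpha|<0.65$.

*Step 1: the phase.* The phase $\bar\varphi$ of the linear arch increases strictly from $0$ to $\pi$. It solves
$$\dot{\bar\varphi}=\cos^2\bar\varphi-D\sin\bar\varphi\cos\bar\varphi+m\sin^2\bar\varphi .$$
With $e(x)=\tan x-x$, equation (3) reads
$$\rho^2\dot\varphi=(\alpha^2-D\alpha\psi+m\psi^2)+(\alpha-D\psi)e(\alpha)+m\psi e(\psi).$$
When $|D|\le\frac32$, the middle term can be negative only if $|\alpha|<\frac32\psi$. In that case it is at least
$$-0.6\,|\alpha|^3\big(\tfrac32\psi-|\alpha|\big)\ge-\psi^4/3\ge-m\psi e(\psi).$$
By scalar comparison, $\varphi\ge\bar\varphi$ from time $s_0$ on. In particular $t'\le s_1$.

Let $\bar\rho(\varphi)$ and $\bar D(\varphi)$ be the radius of the linear arch and the value of $D$ at the moment when its phase equals $\varphi$. Since $D$ is increasing, we have shown that $D(t)\le\bar D(\varphi(t))$ on $[t_0,t')$.

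*Step 2: the amplitude.* Let
$$\Lambda=\log\frac{\rho}{\bar\rho(\varphi)},\qquad q=\alpha^2-\bar D\alpha\psi+m\psi^2>0 .$$
Then $q\,d\Lambda=\alpha\,d\alpha+(m\psi-\bar D\alpha)\,d\psi$. Indeed, both sides agree on the radial vector field, and both vanish along the dilates of the arch.

Put $\omega(x)=\tan x/x$, $\beta=1-\omega(\psi)/\omega(\alpha)$ and $\chi=m\beta/q$. By (1) and Step 1,
$$\dot\Lambda=\frac{(D-\bar D)\,\alpha\tan\alpha}{q}+\chi\psi\dot\psi\le\chi\psi\dot\psi .$$
Now $\beta=\omega(\psi)(\psi\cot\psi-\alpha\cot\alpha)$. We have $\omega(0.46)<1.078$, and $|d(x\cot x)/d(x^2)|\le0.355$ for $|x|\le0.65$. The bound $|\bar D|\le\frac{m+1}2$ gives $|\alpha^2-\psi^2|\le1.3\,q$. Hence
$$|\chi|\le1.078\cdot0.355\cdot1.3\,m\le m/2 .$$

By Lemma 3(a), $\psi$ first increases and then decreases. Since $\Lambda(t_0)\le0$, we get $\Lambda\le mM^2/2$ throughout. By (11), the interval can end only with $\varphi=\pi$. This proves everything up to (12).

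*Step 3: the case $t_0\ge0$.* Let the subscripts $+$ and $-$ denote values at the same height $\psi$ on the way up and on the way down. Then
$$\Lambda(t')\le\int_0^{\max\psi}(\chi_+-\chi_-)\,\psi\,d\psi .$$
Since $J$ decreases, $|\alpha_-|\ge\alpha_+$, and so $\beta_-\ge\beta_+$. Since also $\bar D\ge0$, we have $q_-\ge q_+$.

Where $\alpha_+\le\psi$, we have $\beta_+\le0$, and hence $\chi_+-\chi_-\le0$. Where $\alpha_+>\psi$, we have $\chi_-\ge0$, and hence $\chi_+-\chi_-\le m/2$. At heights of the second kind,
$$\cos^mM\le J_+\le\cos^{m+1}\psi\le e^{-(m+1)\psi^2/2}.$$
So $\psi^2\le-\frac{2m}{m+1}\log\cos M$ there. Integration gives (13). ∎

### 5.3 Proof of Proposition 10

Start from Proposition 9. For each $m$, apply Lemma 12 twice, using the arches of Lemma 11 and the symmetry $(\psi,\alpha)\mapsto(-\psi,-\alpha)$. For the first arch use (9) and (12). For the second use (9), (10) and (13). The numbers are as follows, and (11) holds in each row.

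| $m$ | arch | $a$ | $a'\le$ | $\max\bar\psi\le$ | $M$ | $\lvert\alpha\rvert$ at the next zero is at most |
|---|---|---|---|---|---|---|
| 1 | first | .1243 | .15153 | .15153 | .154 | .1534 |
| 1 | second | .1534 | .5646 | .409 | .46 | .5804 |
| 2 | first | .0943 | .09836 | .0696 | .071 | .0989 |
| 2 | second | .0989 | .3542 | .188 | .2 | .36 |

The use of (13) requires $t_2\ge0$. On $[t_1,t_2]$ we have $|D|\le1$ and $\omega(\alpha),\omega(\psi)\le1.17$, so (3) gives $\dot\varphi<3$. Hence $t_2>t_1+1>0$.

Finally, $z(t_3)\ge0.193$ for $m=1$ and $z(t_3)\ge0.671$ for $m=2$. These give the stated bounds on $D=b-z$. ∎

## 6. The last swing: proof of Proposition 6

By symmetry, assume that $\alpha(t_3)>0$. Consider the maximal interval starting at $t_3$ on which the solution exists and $\alpha>\psi$. We must show that it ends at a point of the open square with $\alpha=\psi$.

On this interval $u$ increases. Put
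$$\sigma=\frac{\cos\psi}{\cos\alpha}>1,\qquad R=\frac{\sin\psi}{\sin\alpha}\in[0,1),\qquad G=\dot u=\sqrt{\sigma^2-1+u^2}.$$
Then $RG=u\sigma$, and (1) gives
$$\dot R=\sigma-DR+\frac{mR^2}\sigma,\qquad \frac{d\log\sigma}{du}=\frac{DG-(m+1)u}{1-u^2}. \tag{14}$$
We use the following constants and barriers.

| $m$ | $d$ | $\kappa$ | $\mu$ | $S(u)$ |
|---|---|---|---|---|
| 1 | .974 | .073 | 1 | $1.196+0.775u-0.07u^2$ |
| 2 | 1.496 | .29 | 1.82 | $1.069+0.66u-0.06u^2$ |

**Step 1: $D<d+\kappa R$.** This holds at $t_3$ by Proposition 10.

For $\sigma\ge1$ and $0\le R\le1$ we have $\sigma+mR^2/\sigma\ge1+\mu R^2$. Indeed, this inequality is linear in $R^2$ and holds at $R=0$ and $R=1$. At a first time with $D=d+\kappa R$, we would therefore have
$$3(\kappa\dot R-\dot D)\ge3\kappa\big(1-dR+(\mu-\kappa)R^2\big)-(b-d-\kappa R).$$
The right side is at least
$$0.0263-0.1404R+0.203R^2\quad(m=1),\qquad 0.199-1.012R+1.331R^2\quad(m=2).$$
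Both quadratics have negative discriminant, so they are positive. This is a contradiction.

**Step 2: $\sigma<S(u)$.** This holds at $t_3$, because $\sec0.5804<1.196$ and $\sec0.36<1.069$.

By Step 1, $DG\le d\cdot G+\kappa u\sigma$. At a first point with $\sigma=S(u)$, equation (14) would therefore give $N\le d\cdot SG$, where
$$N=(1-u^2)\frac{dS}{du}+uS\,(m+1-\kappa S)>0 .$$
So it suffices to show that the polynomial
$$\Pi=N^2-d^2S^2(S^2-1+u^2)$$
is positive on $[0,1]$. We expand it and round the coefficients down, absorbing the terms of degree at least six.

For $m=1$ the result is
$$\Pi\ge0.016+0.056u+u^2\,(0.221-0.393u+0.069u^2+0.157u^3).$$
The cubic in parentheses is convex on $[0,1]$, and its tangent at $u=0.8$ is at least $0.016$ there. So $\Pi>0$.

For $m=2$ the result is
$$\Pi\ge0.07-0.423u+u^2\,(0.897-0.049u-0.372u^2+0.117u^3).$$
The cubic in parentheses is decreasing on $[0,1]$.

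- On $[0,\frac12]$ it is at least $0.79$, and $0.07-0.423u+0.79u^2$ has negative discriminant.
- On $[\frac12,1]$ it is at least $0.593$, and $0.07-0.423u+0.593u^2$ is positive and increasing there.

So again $\Pi>0$.

**Step 3: conclusion.** By Lemma 3(b), the interval is finite. Suppose that it ends because the solution ceases to exist. Then $J\to0$. Since $\cos\alpha\ge\cos\psi/S(1)$, this forces $u\to1$.

However, $G\le\sigma\le S(1)$, and so
$$DG\le(d+\kappa)S(1)=\begin{cases}1.047\cdot1.901<2,&m=1,\\ 1.786\cdot1.669<3,&m=2.\end{cases}$$
By (14), $\log\sigma\to-\infty$ as $u\to1$. This contradicts $\sigma>1$.

Hence the solution reaches $\alpha=\psi$ after its third zero, that is, $\tau$ is turning. This proves Proposition 6 and completes the proof of Theorem 1. ∎
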